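\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\eu}{\mathfrak e}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}

\title{\bf Runge Approximation for $Spin(7)$-Instantons on $\R^8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every compact gauge group, a $Spin(7)$-instanton defined near a compact convex subset of $\R^8$ is a smooth limit of $Spin(7)$-instantons defined on all of $\R^8$. The same holds for any compact set whose complement is a union of hyperplanes. This is an $8$-dimensional counterpart of Donaldson's approximation theorem. The proof fills a slab with a dense lattice of bubbles along parallel Cayley planes, using a deformation theory that is uniform in the number of bubbles.

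As applications, we obtain instantons on $\R^8$ containing any finite number of approximate Fairlie--Nuyts--Fubini--Nicolai instantons with prescribed centres and scales, and a single instanton whose translates approximate every instanton on every convex domain.
\end{abstract}

\tableofcontents

\section{Introduction}

The $Spin(7)$-instanton equation is an $8$-dimensional analogue of the anti-self-duality (ASD) equation. It was written down by Corrigan--Devchand--Fairlie--Nuyts \cite{CDFN}, and its moduli spaces are central to the programme of Donaldson--Thomas \cite{DT} and Donaldson--Segal \cite{DS}. Smooth solutions on all of $\R^8$, which we call \emph{entire}, have a special place in this programme, since they are what one sees on rescaling a degenerating sequence of instantons at the maximum of its curvature.

The known entire instantons come mostly from symmetry, from complex geometry or from lower dimensions. The basic example is the Fairlie--Nuyts--Fubini--Nicolai (FNFN) instanton \cite{FaN,FuN}; see also Lotay--Madsen \cite{LM}, and Loginov \cite{Log} for proposed multi-instanton formulae. Ghosh \cite{Gh} developed the deformation theory of asymptotically conical $Spin(7)$-instantons and found that the virtual dimension at the FNFN instanton is accounted for by dilation and translations. Local solutions, on the other hand, are plentiful by the Cauchy--Kovalevskaya theorem. This raises the question of how large the space of entire instantons is, and which local behaviour it can exhibit.

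In this paper, we show that this space is as large as it can be. \emph{For every compact gauge group and every convex open set $\Omega\subset\R^8$, the entire $Spin(7)$-instantons are $C^\infty_{\rm loc}$-dense in the space of all $Spin(7)$-instantons on $\Omega$.} The gauge group is not enlarged, and there is no smallness or genericity assumption. The main result, Theorem \ref{main}, also covers certain disconnected sets, so that different instantons can be prescribed in different places. We obtain no bound on growth at infinity, and we do not know whether the approximations can be chosen asymptotically conical.

For linear elliptic equations, Runge's theorem is due to Lax \cite{Lax} and Malgrange \cite{Mal}. The closest earlier result is that of Donaldson \cite{Don}, who approximated ASD connections on domains in $S^4$ by global ones. Following Taubes \cite{Tau}, he cancelled a cut-off error by gluing in many small instantons. Related theorems were proved by Matsuo--Tsukamoto \cite{MT} and, for pseudo-holomorphic maps, by Gournay \cite{Gou}. In dimension $8$ a bubble cannot be inserted at a point. It extends along a Cayley submanifold \cite{Tian}, and its moduli are governed by a Fueter equation coupled to the ambient connection \cite{DS,Hay}. Brendle \cite{Bre} and Walpuski \cite{Wal} studied gluing along a fixed Cayley submanifold, where the effect on the background tends to zero. We need the number of Cayley planes to tend to infinity, and their total effect to be large.

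Our construction turns an arbitrary connection into an instanton on a slab, while changing it very little away from the slab. A sufficiently dense lattice of bubbles absorbs any bounded error in three of the seven equations, and the other four become a linear problem. From outside, the lattice looks like a Dirichlet condition, as in the crushed ice problem of Rauch--Taylor \cite{RT}. The price is that the connection along the Cayley planes must be induced by a Fueter map into a hyperk\"ahler quotient, in the sense of Haydys \cite{Hay}. We prove that such connections are dense, which is a Fueter analogue of the theorem of Narasimhan--Ramanan \cite{NR}. That proof borrows Gaussian weights from the theory of Hermitian sums of squares \cite{CD}, and exponentially growing solutions from Sylvester--Uhlmann \cite{SU}. We also treat fast variables as independent coordinates, as in non-linear geometric optics \cite{JMR}.

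The paper is organised as follows. Section \ref{s2} fixes conventions and recalls the one-instanton moduli space. In Section \ref{s3} we prove a perturbation theorem whose constants do not depend on the number of bubbles. In Section \ref{s4} we prove the density of connections induced by Fueter maps. In Section \ref{s5} we combine the two to fill a slab, and deduce the main result.

\section{Preliminaries}\label{s2}

Unless a bundle is mentioned, a connection is a $1$-form with values in the Lie algebra $\g$ of the gauge group $G$. Until Section \ref{s52}, the group $G$ is compact, connected and simple, with trivial centre.

\subsection{The $Spin(7)$-Instanton Equation}

Let $e_0=1,e_1,e_2,e_3$ be the standard basis of $\HH$, and write points of $\R^8=\HH\oplus\HH$ as $(x,y)$. We put $t=y_0$ and $y'=(y_1,y_2,y_3)$. The bilinear map
\[
\mathbf q\big((x,y),(c,b)\big)=(b\bar y+\bar xc,\ xb-cy)
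\]
is the octonionic product $\overline UV$ in Cayley--Dickson coordinates, with the second quaternion conjugated. Its symmetric part is the inner product. Its skew part is a map $\Lambda^2\R^8\to\im\HH\oplus\HH$ with kernel $\Lambda^2_{21}=\mathfrak{spin}(7)$. Hence $A$ is a \emph{$Spin(7)$-instanton} if and only if
\[
E(A)=(E^+(A),E^-(A)):=\tfrac12\sum_{I,J}F_A(\partial_I,\partial_J)\,\mathbf q(\partial_I,\partial_J)=0 .
\]
Write $F_A=F_{xx}+F_{xy}+F_{yy}$. Then $E^+$ is the sum of the self-dual part $F_{yy}^+$ and a term linear in $F_{xx}$, while $E^-=\sum_{p,q}e_pe_qF_A(\partial_{x_p},\partial_{y_q})$. Since $Spin(7)$ is transitive on $S^7$, any unit covector can be taken to be $dt$.

We identify a $1$-form $a=\sum(b_p\,dy_p+c_p\,dx_p)$ with the pair $(b,c)=(\sum e_pb_p,\sum e_pc_p)$. On $\HH\otimes\g$-valued functions define
\[
L=\sum e_p\nabla_{x_p},\quad \bar L=\sum\bar e_p\nabla_{x_p},\quad Rb=\sum(\nabla_{y_p}b)e_p,\quad \bar Rb=\sum(\nabla_{y_p}b)\bar e_p .
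\]
The twisted Dirac operator and its adjoint are
\[
D_A(b,c)=(\bar Rb+\bar Lc,\ Lb-Rc),\qquad -D_A^*(u,v)=(Ru+\bar Lv,\ Lu-\bar Rv).
\]
We have
\begin{equation}\label{expand}
D_Aa+Q(a)=E(A+a)-E(A)-d_A^*a ,
\end{equation}
where $d_A^*a$ occupies the real part of the first component. The term $Q=(Q^+,Q^-)$ is quadratic with constant coefficients, and $Q^-$ is bilinear in $b$ and $c$.

Let $\Delta=\sum\nabla_I^2$. The only curvature term in $\bar RR$ is $F_{yy}^+$, and left and right multiplications commute. Therefore, if $D_A(b,c)=(f^+,f^-)$ and $-D_A^*(u,v)=(k_1,k_2)$, then
\begin{equation}\label{weitz}
\begin{aligned}
\Delta c&=Lf^+-\bar Rf^-+O(|F_{xx}|+|F_{yy}^+|)\,c+O(|F_{xy}|)\,b,\\
\Delta u&=\bar Rk_1+\bar Lk_2+O(|F_{xx}|+|F_{yy}^+|)\,u+O(|F_{xy}|)\,v .
\end{aligned}
\end{equation}
We note that $F_{yy}^-$, which is the large part of the curvature of a bubble, does not appear.

\subsection{A Carleman Inequality}

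Let $\nabla_0=\nabla_{x_0}$ be a metric covariant derivative, and let $B$ be a first order operator in the remaining variables. Suppose that $B$ is symmetric on a space of smooth compactly supported sections which is preserved by $\nabla_0$ and by functions of $x_0$. For $\xi$ in this space put $\varphi=\lambda x_0^2/2$ and $\tilde\xi=e^\varphi\xi$. Expanding the square of $e^\varphi(\nabla_0+B)\xi=\nabla_0\tilde\xi+(B-\varphi')\tilde\xi$ and integrating the cross term by parts, we get
\begin{equation}\label{carl}
\lambda\|\tilde\xi\|^2\le\|e^\varphi(\nabla_0+B)\xi\|^2+\langle[\nabla_0,B]\tilde\xi,\tilde\xi\rangle .
\end{equation}

\begin{lem}\label{ball}
Let $\cL=\nabla_0+B$ be a Dirac-type operator on a closed ball in $\R^2$ or $\R^4$, depending smoothly on a parameter $y$ in a compact box. Suppose that $B$ is formally self-adjoint and that $[\nabla_0,B]$ has order zero and is bounded by $C_0$. Then $\cL$ has a right inverse which preserves smoothness in $(x,y)$. Given $C_0$, its norm from $C^k_yH^l_x$ to $C^k_yH^{l+1}_x$ is bounded by a polynomial in a $C^j$-norm of the coefficients, where $j$ and the degree depend only on $k$ and $l$.
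\end{lem}
\begin{proof}
Inequality \eqref{carl} for $-\cL^*=\nabla_0-B$ gives $\|\xi\|\le C\|\cL^*\xi\|$ on $H^1_0$, with $C$ depending only on $C_0$ and the ball. Hence the Dirichlet problem for the Laplace-type operator $\cL\cL^*$ is uniquely solvable. We take $\cL^*(\cL\cL^*)^{-1}$. The bounds follow from the usual elliptic estimates and differentiation in $y$.
\end{proof}

\subsection{The One-Instanton Moduli Space}

Let $\iota:\im\HH=\mathfrak{sp}(1)\to\g$ be the embedding given by a long root. For $g\in G$ and $\lambda>0$, consider the connection on $\R^4_Y\setminus\{0\}$ given by
\begin{equation}\label{bpst}
s=-\sum_{p=1}^3\frac{\mu_p\,\langle e_pY,dY\rangle}{|Y|^2(\lambda^2+|Y|^2)},\qquad \mu_p=\lambda^2\Ad_g\iota(e_p).
\end{equation}
This is the standard ASD instanton in singular gauge, and the gauge transformation $g\,\iota(Y/|Y|)$ removes its singularity. These connections form the moduli space $\cC$ of centred framed instantons of charge one \cite{AHS}. We use the classical fact that $\cC$ is hyperk\"ahler (see \cite[\S6.1]{DS}, \cite[\S3]{Wal} and \cite{GNT}). When tangent vectors are represented by $L^2$ solutions of $\bar Rb=0$, the metric is the $L^2$ metric and the complex structures are left multiplication by $e_1,e_2,e_3$.

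The Euler field $\eu=\lambda\partial_\lambda$ is represented by $\lambda\partial_\lambda s$. For $\zeta\in\g$, the vector $\zeta\cdot s=[\zeta,s]$ is represented by $-d_s\hat\zeta$, where
\begin{equation}\label{harm}
\hat\zeta=\sum_{j=0,\frac12,1}\Big(\frac{|Y|^2}{\lambda^2+|Y|^2}\Big)^j\zeta_j
\end{equation}
and $\zeta_j$ is the spin $j$ part of $\zeta$ under $\Ad_g\iota$. Indeed, $\hat\zeta$ is the smooth harmonic section of the adjoint bundle with limit $\zeta$. Integration by parts gives $\langle\eu,\zeta\cdot s\rangle=0$ and $\langle e_p\eu,\zeta\cdot s\rangle=-4\pi^2\langle\mu_p,\zeta\rangle$. Since the metric is homogeneous of degree two, $\cC$ is a Riemannian cone with $\nabla\eu=\mathrm{Id}$, and $\mu=(\mu_1,\mu_2,\mu_3)$ is a non-zero multiple of the moment map.

The map $\mu_2+i\mu_3$ is holomorphic for $e_1$, and it identifies $\cC$ with the orbit of highest root vectors in $\g_\C$. In particular, $G_\C$ acts holomorphically on $\cC$. Complex conjugation preserves this orbit and changes the sign of $\mu_1$. For $z\in\C$, let $\Phi_z$ be multiplication by $e^{2z}$. This is the action generated by $\eu$ and $e_1\eu$. It commutes with $G$ and multiplies both the metric and $\mu_1$ by $|e^{2z}|$. From $\nabla(e_1\eu)=e_1$ we get
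\begin{equation}\label{rot}
\Phi_z^*e_p=e^{-2(\im z)e_1}e_p\qquad(p=2,3).
\end{equation}

Let $\alpha=\sum\alpha_p(x,y)\,dx_p$ be $\g$-valued. A map $s(x,y)\in\cC$ is \emph{$\alpha$-Fueter} if
\[
\sum_pe_p\nabla^\alpha_ps=0,\qquad \nabla_p^\alpha s=\partial_{x_p}s+\alpha_p\cdot s .
\]
Here $y$ is only a parameter. The following construction is standard \cite{Hay,Wal}.

\begin{lem}\label{model}
Let $s$ and $\alpha$ be smooth, with $(x,y)$ in a compact product of intervals and circles, and let $s$ be null-homotopic. There are a $G$-bundle $P_0\to\R^4_Y$, trivialised over $\{|Y|\ge\frac12\}$, and connections $\mathbb A=\sum C_p\,dx_p+I$ on $P_0$ in the variables $(x,Y)$, depending smoothly on $y$, such that:
\begin{enumerate}
\item $I$ is equivalent to $s(x,y)$ by a gauge transformation equal to $1$ for $|Y|\ge\frac12$;
\item $C_p-\alpha_p=O(|Y|^{-2})$, with the corresponding bounds on derivatives;
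\item $E^-(\mathbb A)=0$ in the variables $(x,Y)$ wherever $s$ is $\alpha$-Fueter.
\end{enumerate}
\end{lem}
\begin{proof}
Lift $s$ to $(g,\lambda)$ with $g$ null-homotopic. Put $\zeta_p=\partial_pg\,g^{-1}+\alpha_p$ and $C_p=\hat\zeta_p-\partial_pg\,g^{-1}$. The mixed curvature of $\sum C_p\,dx_p+s$ is
\[
\partial_ps-d_sC_p=(\partial_p\lambda)\,\partial_\lambda s-d_s\hat\zeta_p ,
\]
which represents $\nabla_p^\alpha s$. This gives (3), and \eqref{harm} gives (2). Now apply a gauge transformation equal to $g$ near $Y=0$ and to $1$ for $|Y|\ge\frac12$. The result is smooth on the fixed bundle with transition function $\iota(Y/|Y|)$.
\end{proof}

\section{Deformation Theory with Many Bubbles}\label{s3}

In this section we solve \eqref{expand} near connections whose component $F_{yy}^-$ may be very large. We separate the position within a periodic lattice of bubbles from the position in $\R^8$. Sobolev embedding in the latter variables then controls each bubble individually.

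\subsection{Weighted Spaces and Admissible Connections}

Fix $r>0$, and let $T^7$ be a cubical torus of period greater than $2r+10$, with coordinates $\sigma=(x,y')$. Let $\Sigma$ be one of the following:
\begin{itemize}
\item a compact interval with coordinate $t$, in which case we put $h=0$;
\item a torus $S^1\times(\R/h\mathbb Z)^3$ with coordinates $(t,\eta)$, where $0<h<1$.
\end{itemize}
Put $M=T^7\times\Sigma$. We write $\|\cdot\|$ for the $L^2$-norm on $M$, with the $\eta$-torus normalised to have volume one. Translations of $\R^8$ act on $M$, locally if there is a boundary, with $y'$ moving both $\sigma$ and $\eta$. We call the orbits \emph{leaves}. All connections, curvatures and covariant derivatives are taken along the leaves, so the formulae of Section \ref{s2} and integration by parts remain valid.

Let $P\to\Sigma$ be a $G$-bundle with a smooth connection $A^0$, pulled back to $M$, and let $\nabla^0$ be its covariant derivative. Consider a smooth connection $A=A^0+A_x+A_y$, with covariant derivative $\nabla$.

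\begin{defin}
Let $m\ge10$, $\Lambda\ge1$ and $\kappa\ge0$. Let $\rho,W$ be positive locally Lipschitz functions on the interior of $\Sigma$. We call $(A,\rho,W)$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(H1)] $\rho$ is $1$-Lipschitz and vanishes on $\partial\Sigma$. Also $\Lambda^{-1}\le W\le\Lambda/\rho$ and $|dW|\le\Lambda W/\rho$.
\item[(H2)] $|\partial_\sigma^\gamma A_x|\le\Lambda$ and $|\partial_\sigma^\gamma A_y|\le\Lambda W$ for $|\gamma|\le m+9$. Also $|F_A|\le\Lambda\rho^{-2}$ and $|F_{yy}^+|\le\Lambda W+\kappa W^2$.
\item[(H3)] $|F_{xy}|\le\Lambda(1+\chi W)$ for a Lipschitz function $\chi:\Sigma\to[0,1]$ with $\chi+|d\chi|\le\kappa W$.
\item[(H4)] $\|Wu\|\le\Lambda(\|\nabla u\|+\|u\|)$ for all sections $u$ of $\g_P$ vanishing on $\partial M$.
\end{itemize}
\end{defin}

Throughout this section, constants depend only on $m,\Lambda,r,T^7$ and $G$, and $\kappa$ is assumed small in terms of these. Put $\|f\|_k=\sum_{|\gamma|\le k}\|\partial_\sigma^\gamma f\|$ and $N_k(f)=\|f\|_k+\|\rho\nabla^0f\|_k$. We define spaces of $1$-forms $a=(b,c)$ and of pairs $f=(f^+,f^-)$ by the norms
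\[
\|a\|_{\cX_k}=N_k(a)+N_k(\partial_xa)+N_k(Wc),\qquad
\|f\|_{\cY_k}=\|f/W\|_k+\|\partial_xf/W\|_k+\|f^-\|_k .
\]
These are equivalent to Hilbert norms invariant under translation in $\sigma$.

\subsection{The Linear Theory}

\begin{lem}
Let $\psi$ be Lipschitz. Let $\xi=(u,v)$ and $a=(b,c)$ be smooth with $u=c=0$ on $\partial M$, and put $f=D_Aa$. Then
\begin{align}
\|\nabla(\psi u)\|+\|W\psi u\|&\lesssim\||d\psi|u\|+\|\psi D_A^*\xi\|+\|\psi\xi\|,\label{cu}\\
\|\nabla(\psi c)\|+\|W\psi c\|&\lesssim\||d\psi|c\|+\|\psi Lf^+/W\|+\|\psi f^-\|+\|\psi a\|.\label{cc}
\end{align}
\end{lem}
\begin{proof}
We have $\|\nabla(\psi u)\|^2=\||d\psi|u\|^2-\langle\Delta u,\psi^2u\rangle$. Insert \eqref{weitz} and integrate the first two terms by parts. They contribute at most $C\|\psi D_A^*\xi\|(\|\nabla(\psi u)\|+\||d\psi|u\|)$. The curvature terms contribute at most $C\kappa\|W\psi u\|^2+C\|W\psi u\|\|\psi\xi\|$. Now (H4) and absorption give \eqref{cu}. The proof of \eqref{cc} is the same, except that we bound $\langle Lf^+,\psi^2c\rangle$ directly by $\|\psi Lf^+/W\|\|W\psi c\|$.
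\end{proof}

\begin{prop}\label{dual}
If $\xi=(u,v)$ is smooth and supported in $\{|x_0|<r+4\}$, and $u=0$ on $\partial M$, then $\|Wu\|+\|v\|\lesssim\|D_A^*\xi\|$.
\end{prop}
\begin{proof}
Write $L=\nabla_0+L'$, so that $\bar L=\nabla_0-L'$. Up to sign and the order of components, $D_A^*=\nabla_0+B$ with $B(u,v)=(L'u-\bar Rv,\ Ru-L'v)$. This operator is symmetric under the condition $u|_{\partial M}=0$. The diagonal entries of $[\nabla_0,B]$ are $O(|F_{xx}|)$ and the others are $O(|F_{xy}|)$. Put $\mathcal E=\|e^\varphi D_A^*\xi\|$ and take $\lambda\ge1$. By \eqref{carl} and (H3),
\[
\lambda\|\tilde\xi\|^2\le\mathcal E^2+C\|\tilde\xi\|^2+C\|W\chi\tilde u\|\|\tilde\xi\| .
\]
Applying \eqref{cu} with $\psi=e^\varphi$ and with $\psi=\chi e^\varphi$ gives
\[
\|W\tilde u\|\le C(\lambda\|\tilde\xi\|+\mathcal E),\qquad
\|W\chi\tilde u\|\le C(\lambda\kappa\|W\tilde u\|+\mathcal E+\|\tilde\xi\|),
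\]
with $C$ independent of $\lambda$. If $\lambda^2\kappa\le1$, it follows that $\lambda\|\tilde\xi\|^2\le C'(\mathcal E^2+\|\tilde\xi\|^2)$, with $C'$ independent of $\lambda$. We fix $\lambda=2C'$ and require $\kappa\le\lambda^{-2}$.
\end{proof}

\begin{lem}\label{interior}
Let $\psi,\psi_1$ be fixed cut-off functions of $x_0$, with $\psi_1=1$ near the support of $\psi$. If $a$ is smooth and $c=0$ on $\partial M$, then $\|\psi a\|_{\cX_0}\lesssim\|\psi_1D_Aa\|_{\cY_0}+\|\psi_1a\|$.
\end{lem}
\begin{proof}
Put $f=D_Aa$. We shrink the range of $x_0$ slightly at each step. Estimate \eqref{cc} bounds $Wc$ and $\nabla c$. It therefore bounds $Lb=f^-+Rc$, and hence $\partial_xb$, since $A_x$ and $F_{xx}$ are bounded. The formula $D_A^*D_A=\nabla^*\nabla+O(\rho^{-2})$, applied to $\rho a$, which vanishes on $\partial M$, gives $\|\rho\nabla a\|\lesssim\|\rho f\|+\|a\|$. The same argument applies to $\partial_xa$, because $D_A\partial_xa=\partial_xf+O(W)a$. Finally we use $\rho W\lesssim1$, $\rho|dW|\lesssim W$ and $\nabla-\nabla^0=O(W)$.
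\end{proof}

\begin{prop}\label{inverse}
There is a linear map $\mathcal G:\cY_m\to\cX_m$ of norm $\lesssim1$ such that $D_A\mathcal Gf=f$ on $\{|x_0|<r\}$.
\end{prop}
\begin{proof}
Let $f$ be smooth. By Proposition \ref{dual} and the Hahn--Banach theorem, there is $a$ with $\|a\|\lesssim\|f\|_{\cY_0}$ and $\langle a,D_A^*\xi\rangle=\langle f,\xi\rangle$ for all $\xi$ as in that proposition. Let $a_j$ be mollifications of $a$ in $\sigma$. On $\{|x_0|<r+3\}$ they solve the same weak problem with data $f_j$. By Friedrichs' lemma, $f_j\to f$ in $L^2$ together with first $\sigma$-derivatives. The equation is elliptic in the variables of $\Sigma$, so all $\sigma$-derivatives of $a_j$ lie in $H^1$. Since $v$ is unrestricted on $\partial M$, we have $c_j=0$ there. By density, Lemma \ref{interior} applies to $a_j$, and hence its conclusion holds for $a$.

Choose $\psi(x_0)$ equal to $1$ for $|x_0|\le r+1$ and supported in $\{|x_0|<r+2\}$. Choose $\omega(x_0)$ equal to $0$ for $|x_0|\le r$ and to $1$ for $|x_0|\ge r+1$. Then $f-D_A(\psi a)$ is supported where $\omega=1$, and its $\cY_0$-norm is $\lesssim\|f\|_{\cY_0}$. Smooth sections are dense in $\cY_0$. Taking solutions of least norm, we see that
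\[
\mathbf D(a,k)=D_Aa+\omega k
\]
has a linear right inverse $\mathcal G_0:\cY_0\to\cX_0\times\cY_0$ of norm $\lesssim1$.

To gain derivatives, we conjugate by $J=(1-\delta^2\Delta_\sigma)^{m/2}$, with $0<\delta<1$. This operator commutes with $D_{A^0}$. The difference $D_A-D_{A^0}$ has the form
\[
(b,c)\mapsto(A_y*b+A_x*c,\ A_x*b+A_y*c).
\]
Expand its coefficients, and $\omega$, in Fourier series in $\sigma$. By (H2), the term of frequency $n$ maps $\cX_0\times\cY_0$ to $\cY_0$ with norm $\lesssim(1+|n|)^{-m-8}$. Moreover $Je^{in\cdot\sigma}J^{-1}-e^{in\cdot\sigma}=e^{in\cdot\sigma}T_n$, where $T_n$ is a Fourier multiplier of size $\lesssim\delta(1+|n|)^m$. Summing over $n$, we get $J\mathbf DJ^{-1}=\mathbf D+\mathbf K$ with $\|\mathbf K\|\lesssim\delta$. For a small fixed $\delta$, we take $\mathcal G$ to be the first component of $J^{-1}\mathcal G_0(1+\mathbf K\mathcal G_0)^{-1}J$.
\end{proof}

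\subsection{The Non-Linear Equation}

The strength of the quadratic term is measured by
\[
S=\sup_\Sigma\frac{(h^3+\rho^3)^{1/2}}{\rho^2W}.
\]

\begin{lem}\label{product}
We have $\||f||k|/W\|\lesssim S\,N_0(f)N_5(k)$ for all sections $f,k$.
\end{lem}
\begin{proof}
Let $V:\Sigma\to\R$ be the $H^4(T^7)$-norm of $k$. Then $|k|\lesssim V$, and Kato's inequality gives $|dV|\lesssim|\nabla^0k|_{H^4(T^7)}+|k|_{H^5(T^7)}$. Given a point of $M$, let $B$ be the $4$-ball of radius $\rho/2$ in the $y$-directions of its leaf. If $h>0$, then $B$ covers each point of $\Sigma$ at most $C(1+\rho^3/h^3)$ times. So, with our normalisation, $\int_B\phi\lesssim(h^3+\rho^3)\int_\Sigma\phi$ for functions $\phi\ge0$ on $\Sigma$. This also holds if $h=0$. The Sobolev inequality on $B$ gives
\begin{equation}\label{l4}
\|V\|^2_{L^4(B)}\lesssim\rho^{-2}(h^3+\rho^3)N_5(k)^2 .
\end{equation}
By H\"older's inequality and the Sobolev inequality again,
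\[
\int_B|f|^2V^2W^{-2}\lesssim S^2N_5(k)^2\int_B\big(|f|^2+\rho^2|\nabla^0f|^2\big).
\]
We divide by $\rho^4$ and integrate over the centre of $B$.
\end{proof}

\begin{lem}\label{regular}
Let $a\in L^4_yL^\infty_x$ solve $D_Aa+Q(a)=f$ on an open subset of $\R^8$, where $A$ and $f$ are smooth. Then $a$ is smooth. If, along a sequence, $A$ converges smoothly, $f\to0$ smoothly and $a\to0$ in $L^4_yL^\infty_x$, then $a\to0$ in $C^\infty_{\rm loc}$.
\end{lem}
\begin{proof}
The fundamental solution $\Gamma$ of the flat operator satisfies $\int|\Gamma(x,y)|\,dx=C|y|^{-3}$. By the Hardy--Littlewood--Sobolev inequality, it maps $L^p_yL^\infty_x$ to $L^q_yL^\infty_x$ when $1<p<4$ and $1/q=1/p-1/4$. For a cut-off $\psi$ with small support,
\[
\psi a=\Gamma*\big(V\psi a+\psi f+O(|d\psi|)a\big),
\]
where the potential $V$ is small in $L^4_yL^\infty_x$. The map $\Gamma*(V\,\cdot)$ is a contraction on $L^q_yL^\infty_x$ for both $q=4$ and $q=20$. Hence $a\in L^{20}_{\rm loc}$, with a bound linear in the norms of $a$ and $f$. Then $a\in W^{1,10}_{\rm loc}\subset C^0$, and both claims follow by elliptic bootstrapping.
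\end{proof}

\begin{thm}\label{perturb}
There are $\kappa_0,C>0$ with the following property. Suppose that $(A,\rho,W)$ is admissible with $\kappa\le\kappa_0$, and that $f$ is smooth with $CS\|f\|_{\cY_m}\le1$. Then there is $a$ with $\|a\|_{\cX_m}\le C\|f\|_{\cY_m}$ and $D_Aa+Q(a)=f$ on $\{|x_0|<r\}$. In the interior of this region, $a$ restricts to a smooth solution on every leaf.
\end{thm}
\begin{proof}
In the Leibniz expansion of $m$ derivatives of a product, one factor carries at most $m/2\le m-5$ of them. So Lemma \ref{product} bounds $Q/W$ and $\partial_xQ/W$. It also bounds $Q^-=b*(Wc)/W$. Thus
\[
\|Q(a)-Q(a')\|_{\cY_m}\lesssim S(\|a\|_{\cX_m}+\|a'\|_{\cX_m})\|a-a'\|_{\cX_m},
\]
and $a\mapsto\mathcal G(f-Q(a))$ is a contraction on a ball of radius comparable to $\|f\|_{\cY_m}$. By \eqref{l4} and approximation by smooth sections, the fixed point restricts to a solution on each leaf which is locally in $L^4_yL^\infty_x$. Now apply Lemma \ref{regular}.
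\end{proof}

If $f^+$ is imaginary, then \eqref{expand} shows that $E(A+a)=E(A)+f$ on $\{|x_0|<r\}$.

\section{Connections Induced by Fueter Maps}\label{s4}

We call $s=(s_1,\dots,s_N)\in\cC^N$ \emph{free} if the $s_j$ span $\g_\C$; its stabiliser in $G$ is then trivial. We write $\mu(s)=\sum_j\mu(s_j)$. A map $s(x,y)$ with free values determines an \emph{induced connection} $\alpha_s$ in the $x$-directions, by the condition $\nabla^{\alpha_s}_ps\perp\g\cdot s$. The aim of this section is the following theorem.

\begin{thm}\label{NR}
Let $\alpha=\sum\alpha_p(x,y)\,dx_p$ be smooth on $\R^8$, let $K$ be a compact box and let $k\ge0$. There are smooth maps $s:K\to\cC^N$ with free values and $\mu(s)=0$, such that each $s_j$ is $\alpha_s$-Fueter and $\|\alpha_s-\alpha\|_{C^k(K)}$ is arbitrarily small.
\end{thm}

The number $N$ depends on the accuracy. We put $z=x_0+ix_1$.

\subsection{Holomorphic Maps}

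\begin{prop}\label{holo}
There are smooth maps $f:K\to\cC^N$ with free values, such that $\mu_1(f)=0$, $(\nabla_0^{\alpha_f}+e_1\nabla_1^{\alpha_f})f=0$, and $\|\alpha_f-\alpha\|_{C^k(K)}$ is arbitrarily small.
\end{prop}
\begin{proof}
On a larger box choose a smooth $G_\C$-valued map $u$ with $(\partial_0+i\partial_1+\alpha_0+i\alpha_1)u=0$. To see that it exists, note that for fixed $(x_2,x_3,y)$ there is a solution on a large closed $z$-disc, since holomorphic $G_\C$-bundles on $\C$ are trivial. By surjectivity of $\bar\partial$ and the implicit function theorem, the $C^{1,1/2}$ solutions form a smooth principal bundle over the parameters, whose group consists of holomorphic maps to $G_\C$. This bundle has a section because a box is contractible. The section is smooth in the interior by elliptic regularity.

For a point $\xi$ of the larger $x$-box, put
\[
g_\xi(x,y)=u(x,y)u(\xi,y)^{-1}\exp\Big(-\sum_{p=2,3}(x_p-\xi_p)(\partial_pu\,u^{-1}+\alpha_p)(\xi,y)\Big).
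\]
Then $g_\xi$ solves the same equation as $u$. At $x=\xi$ we have $g_\xi=1$ and $(\partial_p+\alpha_p)g_\xi=0$ for $p=2,3$. For $\gamma>0$ put
\[
w_\xi(x)=\exp\Big(\gamma\big(2z(\xi_0-i\xi_1)-\xi_0^2-\xi_1^2-(x_2-\xi_2)^2-(x_3-\xi_3)^2\big)\Big).
\]
This function is holomorphic in $z$, its argument is independent of $x_2,x_3$, and $|w_\xi|=e^{\gamma|z|^2}e^{-\gamma|x-\xi|^2}$. Let $\xi$ run over a grid in the larger box. If $\gamma\to\infty$ and the mesh tends to zero fast enough, then for smooth $H$,
\begin{equation}\label{average}
\frac{\sum_\xi|w_\xi(x)|H(x,y,\xi)}{\sum_\xi|w_\xi(x)|}\longrightarrow H(x,y,x)\quad\text{in }C^\infty(K).
\end{equation}
The same holds when $H$ depends on further parameters in a compact set.

Choose a finite set $\Gamma\subset\cC\subset\g_\C$ which spans $\g_\C$ and is invariant under conjugation. For $\phi:K\to\g$ let $f$ have the components
\[
f_{\xi,v}=w_\xi\Ad(e^{i\phi}g_\xi)v,\qquad v\in\Gamma .
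\]
Its values are free. By \eqref{average}, the function $\mu_1(f)/\sum|w_\xi|$ of $(x,y,\phi)$ converges smoothly to $\sum_v\mu_1(\Ad(e^{i\phi})v)$. This limit vanishes at $\phi=0$. Its derivative there is a non-zero multiple of the positive definite form $\sum_v\langle\zeta\cdot v,\zeta'\cdot v\rangle$. By the implicit function theorem we can choose $\phi$, tending to $0$ in $C^\infty(K)$, so that $\mu_1(f)=0$.

Let $\alpha_0'+i\alpha_1'$ be the transform of $\alpha_0+i\alpha_1$ by the complex gauge transformation $e^{i\phi}$. Then $\alpha_p'\to\alpha_p$ for $p=0,1$, and $(\nabla_0'+e_1\nabla_1')f=0$. The product $\langle\nabla_0'f,\zeta\cdot f\rangle=-\langle e_1\nabla_1'f,\zeta\cdot f\rangle$ is a multiple of $\langle\nabla_1'\mu_1(f),\zeta\rangle=0$, and similarly with $0$ and $1$ exchanged. Hence $\alpha_0',\alpha_1'$ are the first two components of $\alpha_f$.

For $p=2,3$, the derivative of $w_\xi$ contributes a multiple of $\eu$, which is orthogonal to the $G$-orbit. So by \eqref{average} and the choice of $g_\xi$, we have $\langle\nabla_p^\alpha f,\zeta\cdot f\rangle/\sum|w_\xi|\to0$ smoothly. The forms $\langle\zeta\cdot f,\zeta'\cdot f\rangle/\sum|w_\xi|$ converge to the positive definite form above. Hence the last two components of $\alpha_f$ converge to those of $\alpha$ as well.
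\end{proof}

\subsection{From Holomorphic Maps to Fueter Maps}

\begin{proof}[Proof of Theorem \ref{NR}]
We work over the product of an $x$-ball and a $y$-box, with $K$ in its interior. Take $f$ from Proposition \ref{holo} on a larger box. Let $n$ be a large integer, to be fixed in terms of $k$. Replace each component $f_j$ by the $n$ components $e^{2\pi il/n}f_j$. This does not change $\alpha_f$, and now $\mu(f)=0$.

Let $Z$ be the quotient by $G$ of the free part of $\mu^{-1}(0)$. It is hyperk\"ahler \cite{HKLR}, and $\Phi_z$ descends to it. For a map $s$ into the free part of $\mu^{-1}(0)$, the derivative $\nabla^{\alpha_s}s$ is the horizontal lift of the derivative of its projection. So it suffices to solve $\sum e_p\partial_ps=0$ in $Z$ and to control the induced connection of a lift. The projection of $f$, also denoted by $f$, satisfies $\partial_0f+e_1\partial_1f=0$.

We look for $s=\Phi_{\tau z}F$, with $\tau$ large. Since $\eu$ and $e_1\eu$ are horizontal, corresponding lifts of $s$ and $F$ induce the same connection. By \eqref{rot}, the Fueter equation becomes
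\begin{equation}\label{fast}
\sum_p\epsilon_p(2\tau x_1)\,\partial_pF=0,\qquad(\epsilon_0,\dots,\epsilon_3)(\theta)=(1,\ e_1,\ e^{-\theta e_1}e_2,\ e^{-\theta e_1}e_3).
\end{equation}

\emph{Formal solution.} Write $F=\exp_f\nu(x,y,\theta)$ with $\theta=2\tau x_1$. After parallel transport to $f^*TZ$, equation \eqref{fast} reads
\[
\sum_p\epsilon_p(\theta)\big(\partial_pf+\nabla_p\nu+\Theta_p(\nu)+\Theta(\nu)\nabla_p\nu\big)+2\tau e_1(1+\Theta(\nu))\partial_\theta\nu=0,
\]
where $\Theta_p$ and $\Theta$ vanish to second order at $\nu=0$. For $\nu=\sum_{j\ge1}\tau^{-j}\nu_j$ and $\nu_0=0$, the coefficient of $\tau^{-j}$ gives
\begin{equation}\label{recur}
2e_1\partial_\theta\nu_{j+1}+(\nabla_0+e_1\nabla_1)\nu_j+e^{-\theta e_1}(e_2\nabla_2+e_3\nabla_3)\nu_j=P_j .
\end{equation}
Here $P_0=-e^{-\theta e_1}(e_2\partial_2+e_3\partial_3)f$ has mean zero in $\theta$, and $P_j$ depends only on $\nu_1,\dots,\nu_{j-1}$. The case $j=0$ determines the oscillating part of $\nu_1$. Once the oscillating part of $\nu_j$ is known, the mean of \eqref{recur} is a Cauchy--Riemann equation for the mean of $\nu_j$. We solve it on large $z$-discs by Lemma \ref{ball}. The rest of \eqref{recur} determines the oscillating part of $\nu_{j+1}$. By induction, $\nu_j$ is a trigonometric polynomial of degree at most $j$.

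Let $T$ be the composition of $\Phi_{-i\pi/n}$ with the cyclic shift of the index $l$, in the direction for which $Tf=f$. This is an isometry of finite order commuting with $G$, and $dT\circ\epsilon_p(\theta)=\epsilon_p(\theta+2\pi/n)\circ dT$. Averaging each Cauchy--Riemann solution over the powers of $dT$, we arrange that
\begin{equation}\label{sym}
\nu_j(\theta+2\pi/n)=dT\,\nu_j(\theta).
\end{equation}
Truncate the series at $j=n$. The resulting map $F$ solves \eqref{fast} with an error that is $O(\tau^{l-n})$ in $C^l$, for every $l$.

\emph{The induced connection.} Lift $F$ by lifting the geodesics from $f$ horizontally. Then
\[
\alpha_F-\alpha_f=\sum_p\big(\Psi_p(\nu)+\Psi(\nu)\nabla_p\nu\big)dx_p+2\tau\Psi(\nu)\partial_\theta\nu\,dx_1,
\]
where $\Psi_p$ and $\Psi$ are smooth and vanish at $\nu=0$. In the expansion in powers of $\tau^{-1}$ there is no constant term, and the coefficient of $\tau^{-j}$ is a trigonometric polynomial of degree at most $j+1$. By \eqref{sym} it has period $2\pi/n$. It is therefore independent of $\theta$ when $j\le n-2$. Thus
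\[
\|\alpha_F-\alpha_f\|_{C^k}=O(\tau^{-1}+\tau^{k+1-n}).
\]

\emph{Exact solution.} The linearisation of \eqref{fast} at $F$ is $\cL=\sum\epsilon_p(2\tau x_1)\nabla_p=\nabla_0+B$, acting on $F^*TZ$. Since $\epsilon_2,\epsilon_3$ depend only on $x_1$, the operator $B$ is formally self-adjoint. The commutator $[\nabla_0,B]$ is given by the pulled back curvature of $Z$. It is bounded uniformly in $\tau$ because $dF$ is. By Lemma \ref{ball}, $\cL$ has a right inverse from $C_y^{k+1}H_x^{k+4}$ to $C_y^{k+1}H_x^{k+5}$ whose norm is bounded by a power of $\tau$. The non-linear terms in the equation for $\exp_F\nu'$ are affine in $\nabla\nu'$, and satisfy a quadratic estimate between these spaces with a constant bounded by a power of $\tau$.

These powers depend on $k$ but not on $n$. For $n$ large, and then $\tau$ large, the contraction principle gives an exact solution. Its induced connection differs from $\alpha_F$ by $O(\tau^{p(k)-n})$ in $C^k$, for some $p(k)$. It is smooth in $y$ by the implicit function theorem, and smooth on $K$ by elliptic regularity. We fix such an $n>\max(p(k),k+1)$ and let $\tau\to\infty$.
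\end{proof}

\section{Approximation by Entire $Spin(7)$-Instantons}\label{s5}

In this section we glue the maps of Section \ref{s4} into a lattice of bubbles, and correct the result using Section \ref{s3}. A \emph{slab} is the closed region between two distinct parallel hyperplanes. Convergence in $C^\infty(K)$ means uniform convergence on $K$ of every derivative.

\subsection{Filling a Slab}

\begin{thm}\label{slab}
Let $A$ be a smooth connection on $\R^8$, let $B$ be a closed ball, let $\mathcal S$ be a slab, and let $K\subset B\setminus\mathcal S$ be compact. Then $A$ is a limit in $C^\infty(K)$ of smooth connections $A'$ on $\R^8$ such that $E(A')$ vanishes on $B\cap\mathcal S$ and at every point of $B$ where $E(A)$ vanishes.
\end{thm}

The proof occupies this subsection. Choose coordinates so that $\mathcal S=\{t\in J\}$. Choose $r_0$ with $B\subset(-r_0,r_0)^8$ and $J\subset(-r_0,r_0)$. Put $U_j=[-r_0-j,r_0+j]^7$ and $r=r_0+4$. After changing $A$ far away, we regard it as a connection on a large torus $T^7\times S^1$.

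\subsubsection{The Background Connection}

By Theorem \ref{NR} and a cut-off, there are connections $\alpha$ in the $x$-directions on $T^7\times S^1$, arbitrarily close to $A_x$ in $C^\infty$, which are induced over $U_3\times J$ by maps $s=(s_1,\dots,s_N)$ as in that theorem. Compose $s$ with a smooth map $T^7\to U_3$ equal to the identity on $U_2$. We obtain a null-homotopic map on $T^7\times J$ with free values and
\begin{equation}\label{balance}
\sum_j\mu(s_j)=0,
\end{equation}
whose components are $\alpha$-Fueter over $U_2$.

Let $A_1=\alpha+A_y$, and let $\Sigma$ be the closure of $S^1\setminus J$. Take $\rho=\operatorname{dist}(t,\partial\Sigma)$, $W=1/\rho$, $\chi=0$, $\kappa=0$ and $m=30$. These data are admissible, uniformly as $\alpha\to A_x$; condition (H4) follows from the inequalities of Kato and Hardy. Also $S$ is finite. Theorem \ref{perturb}, with $f=E(A)-E(A_1)$, gives $a$ such that $E(A_1+a)=E(A)$ for $|x_0|<r$. By \eqref{l4} and Lemma \ref{regular}, $a\to0$ in $C^\infty(K)$ as $\alpha\to A_x$.

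The equation expresses $\partial_ta$ through $\partial_\sigma a$ and terms at most quadratic in $a$. Since $a\in L^2_tH^{30}_\sigma$, we get $\partial_ta\in L^1_tH^{29}_\sigma$, and inductively $a\in C^j_tH^{29-j}_\sigma$, locally in $\{|x_0|<r\}$. So $a$ is $C^{25}$ up to $\partial\Sigma$ there. As $c/\rho\in L^2$, its $x$-component vanishes on $\partial\Sigma$. Cutting off $a$ in $U_3\setminus U_2$, we obtain a connection $A^{\rm out}$ on $T^7\times\Sigma$, smooth in the interior and $C^{25}$ up to the boundary, with
\[
E(A^{\rm out})=E(A)\ \text{ over }U_2,\qquad A^{\rm out}_x=\alpha\ \text{ on }T^7\times\partial J .
\]

Next, the condition $E^-(\alpha+\beta)=0$ on a $1$-form $\beta$ in the $y$-directions is the linear equation $L\beta=\sum_q(\partial_{y_q}\alpha)e_q$. By Lemma \ref{ball} and a cut-off, there is a smooth connection $A^{\rm in}=\alpha+\beta$ on $T^7\times S^1$ with $E^-(A^{\rm in})=0$ over $U_2\times J$.

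We now fix $\alpha$, $s$, $A^{\rm in}$ and $A^{\rm out}$, with $A^{\rm out}$ as close to $A$ on $K$ as we wish. From here on, constants may depend on these choices but not on $h$.

\subsubsection{The Lattice of Bubbles}

Let $h\to0$ through values for which $|J|/h$ is an integer, and put
\[
\eps=h^{8/5},\qquad\delta=\sqrt{\eps h},\qquad\ell=h^2/\eps=h^{2/5},\qquad\vartheta=\eps/h=(\eps/\delta)^2=(\delta/h)^2=h^{3/5}.
\]
Now let $\Sigma=S^1\times(\R/h\mathbb Z)^3$. Divide the part where $t\in J$ into cubes of side $h$, which we call \emph{cells}. We define a connection $A_h$ on $M=T^7\times\Sigma$.

Outside the cells put $A_h=\omega A^{\rm in}+(1-\omega)A^{\rm out}$. Here $\omega(t)$ equals $1$ within distance $\ell$ of $J$, vanishes beyond distance $2\ell$, and satisfies $|\omega'|\lesssim1/\ell$.

Consider a cell with centre at $t=t_*$, and let $Y$ be the coordinate measured from that centre. Fix $2N$ distinct points $\pm p_1,\dots,\pm p_N$ of $\R^4$. For $k=(j,\pm)$ put $Y_k=(Y\mp\delta p_j)/\eps$. Let $\mathbb A_k$ be the connection given by Lemma \ref{model} for $s_j(\sigma,t_*)$ and $\alpha_*=\alpha(\sigma,t_*)$, pulled back by $Y\mapsto Y_k$. Where all $|Y_k|\ge\frac12$, put
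\[
a_k=\mathbb A_k-\alpha_*,\qquad\hat A=A^{\rm in}+\psi_{\rm o}(|Y|/h)\sum_ka_k ,
\]
where $\psi_{\rm o}=1$ on $[0,\frac14]$ and $\psi_{\rm o}=0$ on $[\frac13,\infty)$. We define $A_h=\hat A$ where all $|Y_k|\ge1$, and
\[
A_h=\mathbb A_k+\psi_{\rm i}(|Y_k|)(\hat A-\mathbb A_k)\quad\text{for }|Y_k|\le1,
\]
where $\psi_{\rm i}=0$ on $[0,\frac23]$ and $\psi_{\rm i}=1$ near $1$. This is a smooth connection on a bundle pulled back from $\Sigma$. For $A^0$ we take its $y$-part at $\sigma=0$.

Let $\rho$ be $\eps$ plus the distance in $\Sigma$ to the set of bubble centres. Put
\[
d=\ell+\operatorname{dist}(t,J),\qquad\varrho=\frac\eps{\rho^2},\qquad W=\frac{\eps^2}{\rho^3}+\frac\varrho{|\log h|}+\frac1d .
\]
On a cell, $\rho\lesssim h$ and $\int W^2\,dY\lesssim\eps^2$. Outside the cells, $\rho$ is comparable to $h+\operatorname{dist}(t,J)$ and $W$ is comparable to $1/d$. So (H1) holds, and
\begin{equation}\label{S}
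S\lesssim h^{3/2}\eps^{-1}|\log h|+\ell h^{-1/2}+1\lesssim h^{-1/10}|\log h| .
\end{equation}

\subsubsection{Estimates}

\begin{lem}\label{error}
On the cells, $|E^+(A_h)|\lesssim\vartheta\varrho^2$, and $|E^-(A_h)|\lesssim\vartheta\varrho$ over $U_2$. Outside the cells, $|F_{yy}|\lesssim1/d$ and $|F_{xx}|+|F_{xy}|\lesssim1$. The same bounds hold for $\sigma$-derivatives of order at most $20$.
\end{lem}
\begin{proof}
Outside the cells, the bounds follow from $A^{\rm out}_x-\alpha=O(\ell)$ on the support of $\omega'$.

On a cell, the $x$- and $y$-parts of $a_k$ are $O(|Y_k|^{-2})$ and $O(\eps^{-1}|Y_k|^{-3})$. Derivatives in $\sigma$ cost nothing. Consider first the region where $\psi_{\rm o}=1$ and all $|Y_k|\ge1$. Since $E$ is quadratic,
\[
E(\hat A)=E(A^{\rm in})+\sum_k\big(E(\mathbb A_k)-E(\alpha_*)\big)+\sum_k(A^{\rm in}-\alpha_*)*a_k+\sum_{k\ne l}a_k*a_l .
\]
By Lemma \ref{model}, the only contributions to the second term come from $F_{xx}$ and from differentiating $a_k$ in the parameter $y'$; for $E^-$ we use here that $\sigma\in U_2$. In the third term, $\alpha-\alpha_*=O(h)$. Recall that the quadratic part of $E^-$ only pairs $x$-parts with $y$-parts. With $\rho'=\max(\rho,\delta)$ we get
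\[
|E^+|\lesssim1+\frac{\eps^2}{\rho^3}+\frac{\eps^4}{\rho^3\rho'^3}\lesssim\vartheta\varrho^2,\qquad
|E^-|\lesssim\frac{\eps^2}{\rho^2}+\frac{h\eps^2}{\rho^3}+\frac{\eps^4}{\rho^3\rho'^2}\lesssim\vartheta\varrho .
\]

Where $|Y_k|\le1$, we have $E^+(\mathbb A_k)=O(1/\eps)$ and, over $U_2$, $E^-(\mathbb A_k)=O(1)$. The $x$- and $y$-parts of $A_h-\mathbb A_k$ are $O(\vartheta)$ and $O(\vartheta/\eps)$, and a $Y$-derivative costs at most $1/\eps$. Hence $E^+=O(\vartheta/\eps^2)$ and $E^-=O(\vartheta/\eps)$, as required.

Finally let $|Y|\ge h/4$. Expand \eqref{bpst} about the centre of the cell. The leading terms of $\sum a_k$ in the $y$-directions cancel by \eqref{balance}. The terms linear in $\delta$ cancel between $p_j$ and $-p_j$. So the $y$-part of $\sum a_k$ is $O(\eps^2\delta^2/h^5)=O(\vartheta\eps^2/h^3)$, while its $x$-part is $O(\eps^2/h^2)$. A $Y$-derivative costs $1/h$. Hence $E^+=O(1+\vartheta\eps^2/h^4)=O(\vartheta\varrho^2)$ and $E^-=O(\eps^2/h^3)=O(\vartheta\varrho)$.
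\end{proof}

The next lemma says that the lattice acts as a Dirichlet condition.

\begin{lem}\label{hardy}
For small $h$, we have $\|Wu\|\lesssim\|\nabla u\|$, where $\nabla$ is the covariant derivative of $A_h$.
\end{lem}
\begin{proof}
On a ball or cube in $\R^4$ containing a point $Y_0$, we have the scale invariant Hardy--Poincar\'e inequality
\begin{equation}\label{HP}
\big\|(\phi-\bar\phi)/|Y-Y_0|\big\|_{L^2}\lesssim\|d\phi\|_{L^2},
\end{equation}
where $\bar\phi$ is the mean of $\phi$.

Consider first a single instanton $s$ as in \eqref{bpst}, on a ball about $0$ of radius at least $\lambda$. By scaling, let $\lambda=1$. The centraliser of $\Ad_g\iota$ and its orthogonal complement are parallel subbundles. Let $\phi$ be the norm of the component of $u$ in the complement. The complement has no non-zero parallel sections over the unit ball $B_1$, so $\|\phi\|_{L^2(B_1)}\lesssim\|\nabla_su\|_{L^2}$. Kato's inequality and \eqref{HP} then give $|\bar\phi|\lesssim\|\nabla_su\|_{L^2}$. Since $|s|\lesssim1/|Y|$ and $s\in L^2(\R^4)$, we obtain, in singular gauge and uniformly in the radius,
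\begin{equation}\label{one}
\|[s,u]\|_{L^2}+\|du\|_{L^2}\lesssim\|\nabla_su\|_{L^2}.
\end{equation}

Now consider a cube lying over a cell, in the $y$-directions of a leaf. Along it $\sigma$ varies by $O(h)$, and we freeze $\sigma$ at one value. Take disjoint balls of radius comparable to $\delta$ about the bubble centres. Let $A'$ be the frozen rescaled instanton in singular gauge on each ball, and zero elsewhere. In this gauge, the $y$-part of $A_h-A'$ is
\[
O\big(1+h\eps^2/\rho^3+(\eps/\delta)\varrho\big)=o(W).
\]
By \eqref{one}, $\|[A',u]\|_{L^2}+\|du\|_{L^2}\lesssim\|\nabla_{A'}u\|_{L^2}$ on the cube. Because $s$ has free values, no non-zero element of $\g$ commutes with all the bubbles. By compactness, this gives $\eps|\bar u|\lesssim\|[A',\bar u]\|_{L^2}$. Both $|A'|$ and $W$ are bounded by a multiple of the reciprocal distance to the bubble centres. Using \eqref{HP} and $\int W^2\,dY\lesssim\eps^2$, we find
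\[
\|Wu\|_{L^2}\lesssim\|du\|_{L^2}+\eps|\bar u|\lesssim\|\nabla_{A'}u\|_{L^2}\le\|\nabla u\|_{L^2}+o(1)\|Wu\|_{L^2}.
\]
We absorb the last term and integrate over all such cubes. This proves the estimate on the cells.

Finally, multiply $|u|$ by a cut-off in $t$ which equals $1$ outside $J$ and vanishes at depth $\ell$ inside $J$. The one-dimensional Hardy inequality bounds $u/d$ outside the cells by $\|\nabla u\|$ and the norm of $u/\ell$ on the cells. Since $1/\ell\le W$ on the cells, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slab}]
We check that $(A_h,\rho,W)$ is admissible with $m=10$, with $\Lambda$ fixed and $\kappa\to0$. We have already verified (H1) and (H4). On the cells, the $x$-part of $A_h$ is $O(1)$ and the $y$-part of $A_h-A^0$ is $O(1+\eps^2/\rho^3)$, together with their $\sigma$-derivatives. There we also have $|F_{xy}|\lesssim1+\eps^2/\rho^3$ and $|F_{yy}|\lesssim\rho^{-2}$. Lemma \ref{error} covers the rest of $M$ and gives $|F_{yy}^+|\lesssim W+\vartheta|\log h|^2W^2$. This proves (H2). For (H3), take $\chi=(\ell/d)^\gamma$ with $\gamma=|\log h|^{-1/2}$. Then $\chi=1$ on the cells, and $\chi+|d\chi|\lesssim(\ell^\gamma+\gamma)W=o(W)$.

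Let $\psi(\sigma)$ be supported in $U_2$ and equal to $1$ on $U_1$. Put
\[
f=\psi\big((1-\omega)E(A)-E(A_h)\big).
\]
This vanishes at distance greater than $2\ell$ from $J$. There are $|J|/h$ cells, so in our normalisation the $L^2$-norm of $\varrho$ over the cells is $\lesssim\eps h^{-2}|\log h|^{1/2}$. By Lemma \ref{error},
\[
\|f\|_{\cY_{10}}\lesssim\vartheta\eps h^{-2}|\log h|^{3/2}+\ell^{1/2}\lesssim h^{1/5}|\log h|^{3/2}.
\]
Together with \eqref{S}, this gives $S\|f\|_{\cY_{10}}\to0$. So Theorem \ref{perturb} provides $a$, tending to $0$ in $\cX_{10}$, such that
\[
E(A_h+a)=(1-\omega)E(A)\quad\text{over }U_1 .
\]

Restrict to the leaf $\eta=y'$. We get a smooth connection over the cube $(-r_0-1,r_0+1)^8$ with the required vanishing. Its bundle is trivialised on both sides of $\mathcal S$. These two pieces are convex and $G$ is connected, so the trivialisations extend over the cube. Cutting off away from $B$ gives $A'$. For small $h$ we have $A_h=A^{\rm out}$ and $f=0$ near $K$. Hence $A'\to A^{\rm out}$ in $C^\infty(K)$, by \eqref{l4} and Lemma \ref{regular}.
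\end{proof}

\subsection{The Main Result}\label{s52}

We call a compact set $K\subset\R^8$ \emph{linearly convex} if every point outside $K$ lies on an affine hyperplane disjoint from $K$. Compact convex sets are linearly convex, and so are products of eight compact subsets of $\R$.

\begin{thm}\label{main}
Let $G$ be any compact Lie group, and let $K\subset\R^8$ be compact and linearly convex. Every $Spin(7)$-instanton on the trivial $G$-bundle over a neighbourhood of $K$ is a limit in $C^\infty(K)$ of entire $Spin(7)$-instantons with gauge group $G$.
\end{thm}
\begin{proof}
The equation splits along the centre and the simple ideals of $\g$. For the centre it is linear. After subtracting the differential of a compactly supported function, we may assume that $d^*A=0$ near $K$. Then $A$ solves the flat Dirac equation near $K$. Since $\R^8\setminus K$ has no bounded component, the Lax--Malgrange theorem \cite{Lax,Mal} approximates $A$ by entire solutions.

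Now let $\g$ be simple. By a cut-off, we may assume that $A$ is smooth on $\R^8$ and is an instanton on an open set $U\supset K$. Let $B_1\supset K$ be a closed ball. The compact set $B_1\setminus U$ is covered by finitely many slabs disjoint from $K$. Apply Theorem \ref{slab} to each in turn. No step destroys the equation at a point of $B_1$ where it already holds. So, given $k$ and $\epsilon>0$, we obtain a smooth connection $A_1$ which is an instanton on $B_1$ and satisfies $\|A_1-A\|_{C^k(K)}<\epsilon/2$.

Take concentric balls $B_j'\subset B_j$ containing $K$, with $B_j'$ in the interior of $B_j$, with $B_j\subset B_{j+1}'$, and with radii tending to infinity. Since $B_j'$ is linearly convex, the same argument inductively gives instantons $A_{j+1}$ on $B_{j+1}$ with $\|A_{j+1}-A_j\|_{C^{k+j}(B_j')}<2^{-j-1}\epsilon$. They converge in $C^\infty_{\rm loc}$ to an entire instanton within $\epsilon$ of $A$ in $C^k(K)$.
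\end{proof}

Exhausting a convex open set by compact convex sets, we get the statement in the introduction.

\begin{cor}\label{convex}
On every convex open subset of $\R^8$, the entire $Spin(7)$-instantons are $C^\infty_{\rm loc}$-dense in the space of all $Spin(7)$-instantons.
\end{cor}

\begin{cor}
Let $p_1,\dots,p_n\in\R^8$ be distinct. There is $r>0$ such that any entire instantons $A_1,\dots,A_n$ can be approximated simultaneously in $C^\infty$, on the respective balls $\overline{B_r(p_j)}$, by a single entire instanton with the same gauge group. In particular, this applies to FNFN instantons with centres $p_j$ and arbitrary scales, with gauge group $Spin(7)$.
\end{cor}
\begin{proof}
In each coordinate, take small disjoint closed intervals about the distinct coordinate values of the $p_j$. The product is a linearly convex union of disjoint boxes, each containing at most one $p_j$. Prescribe $A_j$ near the box containing $p_j$ and the zero connection near the other boxes, and apply Theorem \ref{main}.
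\end{proof}

\begin{cor}
For every compact $G$, there is an entire $Spin(7)$-instanton whose translates approximate every $Spin(7)$-instanton with gauge group $G$ on every convex open set. Such instantons are residual among the entire ones.
\end{cor}
\begin{proof}
We use Birkhoff's transitivity argument. The entire instantons form a closed subset of a separable Fr\'echet space. The union of a cube and a distant translate along a coordinate axis is linearly convex. So by Theorem \ref{main}, for any non-empty open set $\mathcal U$ of entire instantons, those having a translate in $\mathcal U$ form a dense open set. Intersect these over a countable basis, and apply Baire's theorem and Corollary \ref{convex}.
\end{proof}

Finally, we note that some hypothesis on $K$ is needed, in contrast with dimension $4$. A $Spin(7)$-instanton is Yang--Mills, so on the unit ball it satisfies the Pohozaev identity
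\[
\int_{S^7}\big(|F|^2-2|\iota_{\partial_r}F|^2\big)=4\int_{B^8}|F|^2\ge0 .
\]
For non-zero $\omega\in\Lambda^2_7$ and $\zeta\in\g$, the form $d^*(r^{-6}\omega)\otimes\zeta$, where $r$ is the distance to the origin, is a non-flat instanton on $\R^8\setminus\{0\}$. The same identity on the exterior of the ball shows that its boundary integral is negative. Hence the conclusion of Theorem \ref{main} fails for $K=S^7$ whenever $\dim G>0$.

\end{document}
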